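\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{\bf Universality of the Correlation Functions of Ensembles of Asymmetric Real Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

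\begin{abstract}
We find the scaling limits of all correlation functions of the Pfaffian ensembles of Borodin and Sinclair for a general $C^2$ potential. The result covers the bulk and the regular edge, on and off the real axis, for matrices of even or odd size. As a special case we obtain bulk and edge universality for planar symplectic ensembles.
\end{abstract}

\noindent Borodin and Sinclair \cite{BS07} proved that a large class of point processes, modelled on the eigenvalues of a real asymmetric matrix, is Pfaffian. Their theorem allows an arbitrary weight, and its restriction to even size $N$ was soon removed \cite{SW,FM,Si}. The kernel it provides contains the inverse of a skew moment matrix of size about $N$. As far as we know, its limits have been found only for weights where this inverse is explicit. For the real Ginibre ensemble there are four limits, according as one looks in the bulk or at the edge, and on or off the real axis \cite{FN,BS07,BS09}. Other solvable weights are surveyed in \cite{BF}.

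The same class contains the planar symplectic ensembles. Their limits have also been obtained one model at a time; see \cite{ABK,BES} and, for the most recent results in all four regimes, \cite{AAL}. Byun, Ebke and Seo \cite[Question~1]{BES} asked what happens for a general potential. For the determinantal analogue, general potentials are understood in the bulk \cite{Be,AHM} and, in the real-analytic case, at the edge \cite{HW,CW}. Universality is also known for real matrices with independent entries \cite{TV,CES,Os,DY}, which are a different family of models.

Here we will determine all four limits for a general $C^2$ potential. No radial symmetry, analyticity or connectedness of the spectrum is assumed. Off the real axis the limits are those of the complex Ginibre ensemble. On the real axis they form an explicit family, indexed by the microscopic profile of the weight across the axis. The real and the symplectic Ginibre limits are two members of this family. In particular, we answer the question of \cite{BES} at bulk points and regular soft edges. We also extend the Edelman--Kostlan--Shub law \cite{EKS} for the number of real eigenvalues.

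No skew-orthogonal polynomials are used. The kernel is, up to an elementary factor, an average of two characteristic polynomials, as observed for real Ginibre ensembles in \cite{APS}. This makes up for the indefiniteness of the skew form and leads to sharp bounds, by an overcrowding argument in the spirit of Thoma \cite{Th}. We then pass to the limit in the reproducing identity of the kernel, and obtain a convolution equation in the bulk and a Wiener--Hopf equation at the edge. The latter has spurious solutions, which we exclude because they would give a negative variance. Three tools come from the determinantal theory: normal families \cite{AKM}, $\bar\partial$-corrections \cite{Be,AHM}, and the use of the Paley--Wiener--Schwartz theorem at the edge, due to Cronvall and Wennman \cite{CW}.

\section{Point Processes Associated to a Potential}

Let $H$ be the open upper half plane, let $\C_*=\C\setminus\R$, and let $dA$ be Lebesgue measure on $\C$. A \emph{weight} is a measurable function $w:\C\to[0,\infty)$ with $w(\bar z)=w(z)$. The ensemble of \cite{BS07} with weight $w$ is a random conjugation-invariant multiset of $N$ complex numbers, which we call eigenvalues. For $L+2M=N$, the density of $L$ real eigenvalues and $M$ eigenvalues in $H$ is
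\begin{equation}\label{density}
\frac{2^M}{Z_N\,L!\,M!}\prod_{j=1}^L w(x_j)\prod_{k=1}^M w(z_k)\;
\big|\Delta(x_1,\dots,x_L,z_1,\bar z_1,\dots,z_M,\bar z_M)\big|.
\end{equation}
Here $\Delta$ is the Vandermonde determinant, and $Z_N$ normalizes the sum over all $(L,M)$. The ensemble does not change if $w$ is multiplied by $t>0$ on $\R$ and by $t^2$ on $\C_*$. We write $R_{\ell,m}$ for its correlation functions on $\R^\ell\times H^m$, and extend them to $\R^\ell\times\C_*^m$ by symmetry.

A \emph{potential} is a continuous function $Q:\C\to(-\infty,\infty]$, not identically $\infty$, such that
\[
Q(\bar z)=Q(z),\qquad \liminf_{|z|\to\infty}\frac{Q(z)}{\log|z|^2}>1 .
\]
Let $\check Q$ be the largest subharmonic minorant of $Q$ that grows at most like $\log|z|^2+O(1)$, and let $S=\{Q=\check Q\}$. We assume that $Q$ is $C^2$ in a neighborhood of $S$. Then $S$ is compact, $\check Q$ is continuous on $\C$ and harmonic off $S$, $\check Q=\log|z|^2+O(1)$ at infinity, and $\partial\bar\partial\check Q$ is bounded \cite{ST,HM}.

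Let $z_0\in S$ and suppose that $\varrho:=\partial\bar\partial Q(z_0)>0$. We call $z_0$ a \emph{bulk point} if $(Q-\check Q)(z_0+z)=o(|z|^2)$, and in this case we put $\mathbf n=1$ and $J=\R$. We call $z_0$ an \emph{edge point} if there is a unit complex number $\mathbf n$ with
\[
(Q-\check Q)(z_0+\mathbf n z)=2\varrho\,(\re z)_+^2+o(|z|^2),
\]
and in this case we put $J=(-\infty,0]$. At a real edge point $\mathbf n=\pm1$, by symmetry. The microscopic scale is $r_N=(N\varrho)^{-1/2}$.

\begin{rem}
Every interior point of $S$ with $\varrho>0$ is a bulk point. The edge points are the regular free boundary points of the obstacle problem \cite{Ca}. They include every point with $\varrho>0$ near which $S$ is the closure of one side of a $C^1$ curve, and $\mathbf n$ is then the outward normal.
\end{rem}

For the ensemble of size $N$ we use a weight
\[
w_N=a_N\,e^{-NQ}\ \text{ on }\C_*,\qquad w_N=b_N\,e^{-NQ/2}\ \text{ on }\R .
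\]
We consider only those $N$ for which $Z_N>0$. From here on $N$ is large, and $C,c,A$ denote constants that do not depend on $N$. We always impose the following weak global condition.
\begin{itemize}
\item[(W)] $a_N(z)$ and $b_N(z)$ are at most $(N+|z|)^C$, and $a_N(z)\ge(|\im z|/N)^C$ in a fixed neighborhood of $S$.
\end{itemize}
At the point $z_0$ we impose one of two local conditions.
\begin{itemize}
\item[(C)] If $z_0\notin\R$: the functions $\log a_N$ are equicontinuous at $z_0$.
\item[(R)] If $z_0\in\R$: there are a number $b\ge0$ and an even function $a$ such that, pointwise,
\[
a_N(z_0+r_N\zeta)\to a(\im\zeta),\qquad b_N(z_0+r_Nx)\to b .
\]
For some $\alpha\in\R$, the ratio $a(y)/|y|^\alpha$ has a finite positive limit as $|y|\to\infty$. In a fixed neighborhood of $z_0$ we have $b_N\le C$ and
\[
C^{-1}\min(1,Y)^C\le \frac{a_N(z)}{(1+Y)^{\alpha}}\le C,\qquad Y=\sqrt N\,|\im z| .
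\]
If $b=0$, then $b_N$ vanishes identically (so that $N$ is even).
\end{itemize}
We call $(a,b)$ the \emph{profile} of the weights at $z_0$.

\section{Examples of Point Processes Associated to a Potential}

Let $\mathfrak a$ be an even continuous function on $\R$, positive away from $0$. Suppose that $\mathfrak a(y)\ge c|y|^C$ near $0$ and $\mathfrak a(y)\sim c|y|^\alpha$ at infinity. The weights with
\begin{equation}\label{standard}
a_N(z)=\mathfrak a(\sqrt N\im z),\qquad b_N=b
\end{equation}
satisfy (W), and they satisfy (C) or (R) at every point. The profile at a real point is $(\mathfrak a(y/\sqrt\varrho),b)$.

\subsection{Deformations of the Real Ginibre Ensemble}\label{ex:real}

Given a potential $Q$, put $V(z)=Q(z)-|z|^2$. Consider real $N\times N$ matrices $\mathbf Y$, with eigenvalues $\lambda_j$, whose density is proportional to
\[
\exp\Big(-\frac N2\Tr \mathbf Y^{\mathsf T}\mathbf Y-\frac N2\sum_{j=1}^N V(\lambda_j)\Big).
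\]
By the formula of Lehmann--Sommers \cite{LS} and Edelman \cite{Ed}, the eigenvalues have a weight of the form \eqref{standard}, with
\[
\mathfrak a(y)=e^{2y^2}\erfc(\sqrt2\,|y|),\qquad b=1,\qquad \alpha=-1 .
\]
The real Ginibre ensemble is the case $V=0$. A conjugation-invariant choice $V=-2\sum\gamma_j\log|z-c_j|$, with $\gamma_j>0$, multiplies its density by $\prod|\det(\mathbf Y-c_j)|^{N\gamma_j}$.

\subsection{Planar Symplectic Ensembles}\label{ex:symp}

Take $N=2M$, $b=0$ and $\mathfrak a(y)=|y|$. Then \eqref{density} is proportional to
\[
\prod_{j<k}|z_j-z_k|^2|z_j-\bar z_k|^2\prod_{j=1}^M|z_j-\bar z_j|^2e^{-2MQ(z_j)} .
\]
This is the planar symplectic ensemble with potential $Q$. For $Q=|z|^2$ it is the quaternion Ginibre ensemble.

\section{The Matrix Kernel and Its Reproducing Property}

In this section $w=w_N$. For $0\le n<N$ let
\[
e_n(z)=z^n,\qquad \epsilon_n(x)=\frac12\int_\R e_n(t)\sgn(t-x)\,w(t)\,dt .
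\]
If $N$ is odd, adjoin $e_N=0$ and $\epsilon_N=\frac12$. Let $\mathbf U$ be the antisymmetric matrix whose rows of index $n<N$ are given by
\[
U_{n,n'}=2\int_\R e_n\epsilon_{n'}\,w\,dx+2i\int_{\C_*}e_n(z)e_{n'}(\bar z)\sgn(\im z)\,w(z)\,dA(z).
\]
Its Pfaffian is $Z_N$. With $[\mu_{n,n'}]=\mathbf U^{-\mathsf T}$, define
\[
\kappa_N(z,z')=2\sum\mu_{n,n'}\,e_n(z)e_{n'}(z'),\qquad
\sigma_N(z,x)=2\sum\mu_{n,n'}\,e_n(z)\epsilon_{n'}(x).
\]
To any triple $(\kappa,\sigma,w)$ we attach a matrix kernel $K$. For $x,x'\in\R$ and $z,z'\in H$ it is given by
\[
K(x,x')=\begin{bmatrix}\kappa(x,x')&\sigma(x,x')\\ -\sigma(x',x)&\int_x^{x'}\sigma(t,x')w(t)\,dt+\frac12\sgn(x-x')\end{bmatrix},
\]
\[
K(z,z')=\begin{bmatrix}\kappa(z,z')&i\kappa(z,\bar z')\\ i\kappa(\bar z,z')&-\kappa(\bar z,\bar z')\end{bmatrix},\qquad
K(z,x)=\begin{bmatrix}\kappa(z,x)&\sigma(z,x)\\ i\kappa(\bar z,x)&i\sigma(\bar z,x)\end{bmatrix},
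\]
and $K(x,z)=-K(z,x)^{\mathsf T}$. For points $\gamma_1,\dots,\gamma_n\in\R\cup H$ put
\[
\mathcal R[\kappa,\sigma,w](\gamma_1,\dots,\gamma_n)=\prod_{j=1}^n w(\gamma_j)\cdot\Pf\big[K(\gamma_j,\gamma_k)\big]_{j,k=1}^n .
\]

\begin{thm}[{\cite{BS07,BS09} for even $N$, \cite{Si} for odd $N$}]\label{thm:pf}
For $\mathbf x\in\R^\ell$ and $\mathbf z\in H^m$,
\[
R_{\ell,m}(\mathbf x,\mathbf z)=\mathcal R[\kappa_N,\sigma_N,w](\mathbf x,\mathbf z).
\]
\end{thm}

\begin{rem}
We follow the sign convention of \cite{BS07} and have moved the weights out of the Pfaffian, one factor for each real point and each conjugate pair.
\end{rem}

Let $\chi$ be the monic polynomial whose zeros form the ensemble of size $N-2$ with the same weight $w$, and let
\[
g_N(z)=\frac{2Z_{N-2}}{Z_N}\,\E|\chi(z)|^2 .
\]
This is a finite sum of squared moduli of polynomials of degree at most $N-2$, so $\log g_N$ is subharmonic. Also $g_N(\bar z)=g_N(z)$.

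\begin{lemma}\label{lem:alg}
We have $\partial_x\sigma_N(z,x)=-\kappa_N(z,x)w(x)$, and
\begin{equation}\label{CS}
R_{0,1}(z)=2|\im z|\,w(z)g_N(z),\qquad |\kappa_N(z,z')|\le|z-z'|\sqrt{g_N(z)g_N(z')} .
\end{equation}
Every polynomial $f$ of degree less than $N$ satisfies
\begin{equation}\label{repro}
f(z)=\int_\R f(x)\sigma_N(z,x)w(x)\,dx+i\int_{\C_*}f(z')\kappa_N(z,\bar z')\sgn(\im z')w(z')\,dA(z').
\end{equation}
For every bounded Borel set $B\subset H$,
\begin{equation}\label{var}
\iint_{B^2}\big(|\kappa_N(z,\bar z')|^2-|\kappa_N(z,z')|^2\big)w(z)w(z')\,dA\,dA\le\int_B R_{0,1}\,dA .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $\epsilon_n'=-e_nw$. For $f=e_k$ the right side of \eqref{repro} is $\sum\mu_{n,n'}e_n(z)U_{k,n'}=e_k(z)$.

The formula for $R_{0,1}$ is read off from \eqref{density}. Theorem~\ref{thm:pf} gives a second formula, $R_{0,1}(z)=i\kappa_N(z,\bar z)w(z)$ on $H$. The two agree on an open set where $w>0$. By polarization,
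\[
\kappa_N(z,z')=(z'-z)\,\frac{2Z_{N-2}}{Z_N}\,\E[\chi(z)\chi(z')] ,
\]
and the Cauchy--Schwarz inequality gives \eqref{CS}.

In particular $\kappa_N$ has real coefficients. Hence by Theorem~\ref{thm:pf} the integrand on the left of \eqref{var} is $R_{0,1}(z)R_{0,1}(z')-R_{0,2}(z,z')$. So \eqref{var} says that the number of eigenvalues in $B$ has non-negative variance.
\end{proof}

\section{Kernel Asymptotics for a General Potential}

We begin away from the real axis.

\begin{thm}\label{thm:C}
Let $z_0\notin\R$ be a bulk or edge point, and assume {\rm(W)} and {\rm(C)}. Put $z_k=z_0+\mathbf n r_N\zeta_k$. Then, locally uniformly in $\zeta_1,\dots,\zeta_m\in\C$,
\[
\lim_{N\to\infty}r_N^{2m}R_{0,m}(\mathbf z)=\det\Big[\frac1\pi\,
e^{\zeta_j\bar\zeta_k-|\zeta_j|^2/2-|\zeta_k|^2/2}\,\Theta(\zeta_j+\bar\zeta_k)\Big]_{j,k=1}^m ,
\]
where $\Theta=1$ at a bulk point and $\Theta(s)=\frac12\erfc(s/\sqrt2)$ at an edge point.
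\end{thm}

The limits on the real axis require some notation. To a profile $(a,b)$ we attach the odd function
\begin{equation}\label{symbol}
\tau(k)=\frac{\pi b^2e^{-k^2/2}}{k}+\tau_c(k),\qquad
\tau_c(k)=\pi\int_\R\sgn(y)\,a(y)\,e^{-2(y-k/2)^2}dy .
\end{equation}
Put $q(k)=k\tau(k)$ if $b>0$, and $q(k)=\tau(k)/k$ if $b=0$. Since
\begin{equation}\label{sinh}
\tau_c(k)=2\pi e^{-k^2/2}\int_0^\infty a(y)e^{-2y^2}\sinh(2ky)\,dy,
\end{equation}
the function $q$ is smooth, even and strictly positive. Its Wiener--Hopf factor is
\[
q_+(k)=\exp\Big(\frac{k}{2\pi i}\int_\R\frac{\log q(t)}{t^2-k^2}\,dt\Big),\qquad \im k>0,
\]
and we use the same symbol for its boundary values on $\R$. Define entire functions $h$ and $p$ by
\[
h(t)=\frac1{2\sqrt\pi}\int_\R\frac{e^{ikt-k^2/4}}{q_+(-k)}\,dk,\qquad
p(t)=\begin{cases}h(t)&\text{if }b>0,\\[2pt] \int_{-\infty}^th(s)\,ds&\text{if }b=0.\end{cases}
\]
Write $h_\zeta(t)=h(t-\zeta)$ and $p_\zeta(t)=p(t-\zeta)$, and set
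\begin{align*}
\kappa_J(\zeta,\zeta')&=\frac12\int_J\big(p_\zeta\,p_{\zeta'}'-p_\zeta'\,p_{\zeta'}\big)\,dt,\\
\sigma_J(\zeta,x)&=b\int_Jh_\zeta h_x\,dt+\frac b2\,h(-\zeta)\int_{\R\setminus J}h_x\,dt .
\end{align*}
Finally, let $w_\infty=b$ on $\R$ and $w_\infty(\zeta)=a(\im\zeta)e^{-2(\im\zeta)^2}$ on $\C_*$.

\begin{thm}\label{thm:R}
Let $z_0\in\R$ be a bulk or edge point, and assume {\rm(W)} and {\rm(R)}. Let $\xi_1,\dots,\xi_\ell\in\R$ and $\zeta_1,\dots,\zeta_m\in H$, and put $x_j=z_0+\mathbf n r_N\xi_j$ and $z_k=z_0+\mathbf n r_N\zeta_k$. Then
\[
\lim_{N\to\infty}r_N^{\ell+2m}R_{\ell,m}(\mathbf x,\mathbf z)
=\mathcal R[\kappa_J,\sigma_J,w_\infty](\xi_1,\dots,\xi_\ell,\zeta_1,\dots,\zeta_m).
\]
The convergence is bounded on bounded sets. It is locally uniform if the convergence in {\rm(R)} is.
\end{thm}

\begin{rem}
In the bulk no factorization is needed, since Parseval's identity gives
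\begin{equation}\label{bulk}
\begin{aligned}
\kappa_\R(\zeta,\zeta')&=\frac12\int_\R\frac{\sin k(\zeta'-\zeta)}{\tau(k)}\,e^{-k^2/2}dk,\\
\sigma_\R(\zeta,x)&=\frac b2\int_\R\frac{\cos k(x-\zeta)}{k\tau(k)}\,e^{-k^2/2}dk\qquad(b>0).
\end{aligned}
\end{equation}
Thus, when $b>0$, the limiting density of real eigenvalues in the bulk is
\begin{equation}\label{delta}
\delta=\frac{b^2}2\int_\R\frac{e^{-k^2/2}}{k\tau(k)}\,dk .
\end{equation}
\end{rem}

\begin{cor}\label{cor:symp}
For a planar symplectic ensemble, the limits at all bulk and edge points are independent of $Q$. Off the real axis they are given by Theorem~\ref{thm:C}. On the real axis they are given by Theorem~\ref{thm:R} with $a(y)=|y|$, $b=0$ and
\[
\kappa_J(\zeta,\zeta')=\frac1{2\sqrt{2\pi}}\int_J\big(f_\zeta f_{\zeta'}'-f_\zeta'f_{\zeta'}\big)\,dt,\qquad f_\zeta(t)=\erfc(\zeta-t).
\]
In particular $\kappa_\R(\zeta,\zeta')=\sqrt{2/\pi}\,\erf\big((\zeta'-\zeta)/\sqrt2\big)$.
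\end{cor}

Up to scaling, this is the Wronskian kernel that Akemann, Byun and Kang \cite{ABK} found for $Q=|z|^2$.

\begin{cor}\label{cor:real}
For the matrices of Section~\ref{ex:real}, the limits at real bulk and edge points depend on $V$ only through $\varrho=1+\partial\bar\partial V(z_0)$. If $\varrho=1$, they are those of the real Ginibre ensemble. The density $\delta$ is a strictly decreasing function of $\varrho$, so the real Ginibre bulk limit occurs for no other value of $\varrho$.
\end{cor}

For $\varrho=1$ one has $\tau(k)=\pi/k$ and $h(t)=e^{-t^2}/\sqrt\pi$, and \eqref{bulk} becomes
\[
\kappa_\R(\zeta,\zeta')=\frac{\zeta'-\zeta}{\sqrt{2\pi}}\,e^{-(\zeta-\zeta')^2/2},\qquad
\sigma_\R(\zeta,x)=\frac1{\sqrt{2\pi}}\,e^{-(\zeta-x)^2/2},
\]
as in \cite{BS07}. The corollary also shows that the dependence on the profile in Theorem~\ref{thm:R} cannot be removed.

\begin{cor}\label{cor:count}
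Let the weights have the form \eqref{standard} with $b>0$, and suppose that almost every point of $S\cap\R$ is a bulk point. Let $\delta(x)$ be the number \eqref{delta} for the profile at $x$. Then the number $L$ of real eigenvalues satisfies
\[
\lim_{N\to\infty}\frac{\E L}{\sqrt N}=\int_{S\cap\R}\delta(x)\sqrt{\partial\bar\partial Q(x)}\,dx .
\]
\end{cor}

For the real Ginibre ensemble the right side is $\sqrt{2/\pi}$, the constant of \cite{EKS}.

\begin{rem}
We prove no rate of convergence. We do not treat singular points of $\partial S$, points where $\varrho=0$, hard edges, or base points that move with $N$. The Mahler measure weights of \cite{BS07} are not covered, because their potential is not $C^2$.
\end{rem}

\section{Proofs}

Fix a bulk or edge point $z_0$. By symmetry we may assume that $z_0\in H$, or that $z_0\in\R$ and $\mathbf n=1$. Throughout, we use the coordinates
\[
z=z_0+\mathbf n r_N\zeta,\qquad\zeta=x+iy,
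\]
and their primed versions. By Taylor's formula and the identity $|\zeta|^2=\re\zeta^2+2y^2$, there are quadratic polynomials $P_N$ such that
\[
\psi_N(\zeta):=NQ(z)-\re P_N(\zeta)\to2y^2
\]
locally uniformly. If $z_0$ is real, $P_N$ has real coefficients. By the definition of bulk and edge points,
\[
\varphi_N(\zeta):=N\check Q(z)-\re P_N(\zeta)\to\varphi(\zeta):=
\begin{cases}2y^2&\text{if }J=\R,\\ 2y^2-2x_+^2&\text{if }J=(-\infty,0],\end{cases}
\]
locally uniformly. The functions $\varphi_N$ are subharmonic, their Laplacians are uniformly bounded, and $\varphi_N\le\psi_N$.

\subsection{Bounds on the Kernel}

Define
\[
\rho_N(z)=\begin{cases}a_N(z_0)&\text{if }z_0\in H,\\ N^{-1/2}\big(1+\sqrt N|\im z|\big)^{\alpha+1}&\text{if }z_0\in\R .\end{cases}
\]

\begin{lemma}\label{lem:wegner}
We have $g_N\le N^Ce^{N\check Q}$ on $\C$. In a fixed neighborhood of $z_0$ we have $g_N\le CNe^{NQ}/\rho_N$.
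\end{lemma}

\begin{proof}
Put $r=N^{-1/2}$ and $\omega=|\im z|\,a_N$. Let $z$ lie in a small neighborhood of $S$, and let $\phi\ge0$ have subharmonic logarithm. Then $\log\phi-NQ+CN|\cdot-z|^2$ is subharmonic on the disk $B(z,r)$. The sub-mean value inequality and Jensen's inequality give
\begin{equation}\label{submean}
\phi(z)e^{-NQ(z)}\le \frac{CN}{\Omega(z)}\int_{B(z,r)}\phi\,\omega\,e^{-NQ}dA,
\end{equation}
where $\log\Omega(z)$ is the mean of $\log\omega$ over $B(z,r)$. The logarithm is locally integrable, so $\Omega\ge N^{-C}$ by (W). Near $z_0$, condition (C) or (R) gives $\Omega\ge c\rho_N$ and $\omega\le C\rho_N$. Moreover $\rho_N$ varies by at most a constant factor on any disk of radius $6r$.

Let $n(z)=\int_{B(z,r)}R_{0,1}\,dA$. This is the expected number of non-real eigenvalues in $B(z,r)$, so $n(z)\le N$. By \eqref{CS} and \eqref{submean},
\[
g_N(z)e^{-NQ(z)}\le CN\,n(z)/\Omega(z).
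\]
This proves the first bound on $S$. It extends to $\C$ by the maximum principle, because $\log g_N-N\check Q$ is subharmonic off $S$ and tends to $-\infty$ at infinity. For the second bound it suffices to show that $n\le C$ near $z_0$.

Suppose that a polynomial $\chi$ has at least $k$ zeros in $B(z,r)$, where $z$ is near $z_0$. On $B(z,5r)$ the function $NQ$ differs from a harmonic function by $O(1)$. Divide $\chi$ by the linear factors belonging to $k$ of these zeros. Each factor has modulus at most $2r$ on $B(z,r)$ and at least $4r$ on $\partial B(z,5r)$. The maximum principle therefore gives
\[
\sup_{B(z,r)}|\chi|^2e^{-NQ}\le C4^{-k}\sup_{B(z,5r)}|\chi|^2e^{-NQ}.
\]
Together with \eqref{submean}, this yields
\begin{equation}\label{zeros}
\int_{B(z,r)}|\chi|^2\omega e^{-NQ}dA\le C4^{-k}\int_{B(z,6r)}|\chi|^2\omega e^{-NQ}dA .
\end{equation}

By \eqref{CS}, $n(z)$ is $4Z_{N-2}/Z_N$ times the expectation of the left side of \eqref{zeros}. Split this expectation according to whether $\chi$ has at least $k$ zeros in $B(z,r)$. By \eqref{zeros}, the part where it does is at most $C4^{-k}\int_{B(z,6r)}R_{0,1}\,dA$. By \eqref{density}, the other part is the expected number of non-real eigenvalues $\lambda\in B(z,r)$ of the ensemble of size $N$ for which fewer than $k$ eigenvalues other than $\lambda,\bar\lambda$ lie in $B(z,r)$. There are never more than $k+1$ such eigenvalues.

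Cover $B(z,6r)$ by a bounded number of disks of radius $r$, and fix $k$ large. We obtain
\[
n(z)\le k+1+\tfrac12\sup_{|z'-z|\le6r}n(z') .
\]
For $z$ in a smaller neighborhood of $z_0$ this may be iterated $c\sqrt N$ times. Hence $n(z)\le2(k+1)+2^{-c\sqrt N}N\le C$.
\end{proof}

Put $\Gamma_N(\zeta)=r_N^2\,\rho_N(z_0)\,g_N(z)\,e^{-\re P_N(\zeta)}$. Let $\beta=0$ if $z_0\in H$, and $\beta=\alpha+1$ if $z_0\in\R$.

\begin{lemma}\label{lem:Gamma}
For all $\zeta\in\C$,
\[
\limsup_{N\to\infty}\Gamma_N(\zeta)\le C(1+|y|)^{-\beta}e^{2y^2},\qquad
\Gamma_N(\zeta)\le C(1+|\zeta|)^Ae^{\varphi_N(\zeta)} .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:wegner} gives $\Gamma_N\le C(1+|y|)^{-\beta}e^{\psi_N}$ when $z$ is in a fixed neighborhood of $z_0$. This proves the first bound. It also proves the second when $|\zeta|\le1$, and when $z\in S$ is near $z_0$, since $\psi_N=\varphi_N$ on $S$. On the rest of $S$ we have $|\zeta|\ge c\sqrt N$ and $\Gamma_N\le N^Ce^{\varphi_N}$, so the second bound holds there too, for a suitable $A\ge0$.

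Outside the union of $S$ and the disk $|\zeta|\le1$, the function $\log\Gamma_N-\varphi_N-A\log|\zeta|$ is subharmonic. It is at most $C$ on the boundary and tends to $-\infty$ at infinity. Hence it is at most $C$.
\end{proof}

\subsection{Test Polynomials}

Let $\Sch$ be the Schwartz space on $\R$, and let $\la\cdot,\cdot\ra$ be its bilinear pairing with $\Sch'$. We write $\Sch_J$ and $\Sch'_J$ for the elements supported in $J$. We put $\D=-i\,d/dt$ and $\wh v(k)=\int v(t)e^{-ikt}dt$. For $v\in\Sch'$ define
\[
\G v(\zeta)=\big\la v,\,e^{-(\cdot-\zeta)^2}\big\ra .
\]
This is the Bargmann transform, up to a dilation and a Gaussian factor. In this normalization, Bargmann's theorem \cite{Ba} states that $\G$ is a bijection from $\Sch'$ onto the entire functions that are $O\big((1+|\zeta|)^Ae^{y^2}\big)$ for some $A$.

\begin{lemma}\label{lem:G}
\begin{enumerate}
\item If $F$ is entire and $|F|^2\le C(1+|\zeta|)^Ae^{\varphi}$, then $F=\G v$ with $v\in\Sch_J'$.
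\item If $u\in\Sch_J$, then $|\G u|^2e^{-\varphi}$ decays faster than every power of $|\zeta|$.
\item If $u\in\Sch$, $v\in\Sch'$ and $y\in\R$, then
\begin{equation}\label{pars}
e^{-2y^2}\int_\R\G u(x+iy)\,\G v(x-iy)\,dx=\pi\big\la e^{-2(y-\D/2)^2}v,\,u\big\ra .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The function $e^{\zeta^2}\G v(\zeta)$ is the Laplace transform $\la e^{-t^2}v,e^{2\zeta t}\ra$. At an edge point, the hypothesis of (1) makes it polynomially bounded for $x\ge0$. The Paley--Wiener--Schwartz theorem then gives the support of $v$.

For (2), note that $|\G u(\zeta)|e^{-y^2}=\big|\int u(t)e^{-(t-x)^2}e^{2iyt}dt\big|$ decays rapidly in $\zeta$. If $u$ is supported in $(-\infty,0]$, then integration by parts shows that $e^{\zeta^2}\G u(\zeta)$ also decays rapidly in the half plane $x\ge0$.

Part (3) is Parseval's identity, because $x\mapsto\G v(x+iy)$ has Fourier transform $\sqrt\pi\,\wh v(k)e^{-ky-k^2/4}$.
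\end{proof}

The function $y\mapsto e^{-2(y+\D/2)^2}u$ decays rapidly with values in $\Sch$. We may therefore integrate \eqref{pars} against any polynomially bounded function of $y$, and take the integral inside the pairing.

The next lemma transfers these functions to finite $N$. At the edge, a $\bar\partial$-correction loses both decay and degree. We recover both by inserting zeros beforehand and dividing them out afterwards.

\begin{lemma}\label{lem:test}
Let $u\in\Sch_J$ and $n\ge3$. There are polynomials $f_N$ of degree less than $N$ such that $F_N(\zeta)=f_N(z)e^{-P_N(\zeta)/2}$ converges locally uniformly to $\G u$, and
\[
|F_N(\zeta)|\le C_{u,n}(1+|\zeta|)^{2-n}e^{\varphi_N(\zeta)/2},\qquad\zeta\in\C .
\]
\end{lemma}

\begin{proof}
We may assume that $u\ne0$. Let $\Phi=\zeta^n\G u$. Choose $R_N\to\infty$ so slowly that $|\varphi_N-\varphi|\le1$ for $|\zeta|\le R_N+1$. Let $\eta_N$ be a cutoff with bounded gradient, equal to $1$ for $|\zeta|\le R_N$ and to $0$ for $|\zeta|\ge R_N+1$. H\"ormander's theorem \cite[Theorem~4.4.2]{Ho}, which holds for every subharmonic weight, gives a solution of $\bar\partial v_N=\Phi\,\bar\partial\eta_N$ with
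\[
\int\frac{|v_N|^2e^{-\varphi_N}}{(1+|\zeta|^2)^2}\,dA\le C\int|\Phi\,\bar\partial\eta_N|^2e^{-\varphi_N}dA .
\]
The right side tends to $0$ by Lemma~\ref{lem:G}(2). Hence the entire functions $\Phi_N=\eta_N\Phi-v_N$ converge locally uniformly to $\Phi$, and
\[
\int\frac{|\Phi_N|^2e^{-\varphi_N}}{(1+|\zeta|^2)^2}\,dA\le C .
\]
The Laplacians of the $\varphi_N$ are bounded, so the sub-mean value inequality on unit disks gives $|\Phi_N|\le C(1+|\zeta|)^2e^{\varphi_N/2}$. By the growth of $\check Q$ and Liouville's theorem, $\Phi_Ne^{P_N/2}$ is a polynomial of degree at most $N+2$.

By Hurwitz's theorem, $\Phi_N$ has $n$ zeros $\zeta_{N,1},\dots,\zeta_{N,n}$ that tend to $0$. Put $F_N=\Phi_N/\prod_j(\zeta-\zeta_{N,j})$. Convergence and the stated bound are clear for $|\zeta|\ge1$, and they follow for $|\zeta|\le1$ from the maximum principle. The degree of $f_N$ is at most $N+2-n$.
\end{proof}

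The last preliminary will remove the spurious solutions at the edge. For $c\in\C$ let
\[
k_c(\zeta,\zeta')=\int_{-\infty}^0e^{2i(y-y')t}e^{-(t-x)^2-(t-x')^2}dt+c\,e^{-x^2-x'^2},
\]
and let $B_T=\{0\le x\le1,\ 0\le y\le T\}$.

\begin{lemma}\label{lem:mode}
If $\iint_{B_T^2}|k_c|^2\,dA\,dA=O(T)$ as $T\to\infty$, then $c=0$.
\end{lemma}

\begin{proof}
One integration by parts gives $|k_0|\le C/(1+|y-y'|)$ on $B_T^2$. So $k_0$ has norm $O(\sqrt T)$ in $L^2(B_T^2)$, while the norm of $k_c-k_0$ is a positive constant times $|c|T$.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:C}}

Suppose first that $N$ is even. Put
\[
\mathcal K_N(\zeta,\zeta')=i\,r_N^2\,a_N(z_0)\,\kappa_N(z,\bar z')\,
e^{-P_N(\zeta)/2-\overline{P_N(\zeta')}/2}.
\]
This kernel is Hermitian and is entire in $\zeta$ and $\bar\zeta'$. By \eqref{CS},
\[
|\mathcal K_N(\zeta,\zeta')|\le|z-\bar z'|\sqrt{\Gamma_N(\zeta)\Gamma_N(\zeta')} .
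\]
By Lemma~\ref{lem:Gamma} the $\mathcal K_N$ form a normal family. Let $\mathcal K$ be the limit along a subsequence.

With the same normalization, $\kappa_N(z,z')$ is $O(r_N)$ on compact sets, because of the factor $|z-z'|$ in \eqref{CS}. So the diagonal entries of the blocks in Theorem~\ref{thm:pf} disappear in the limit, and the Pfaffian becomes a determinant. Along the subsequence,
\[
r_N^{2m}R_{0,m}(\mathbf z)\to\det\big[\mathcal K(\zeta_j,\zeta_k)e^{-y_j^2-y_k^2}\big]_{j,k=1}^m .
\]
It remains to identify $\mathcal K$.

Let $u\in\Sch_J$. Insert the polynomials of Lemma~\ref{lem:test} in \eqref{repro}, with $n$ large, and multiply by $e^{-P_N(\zeta)/2}$. Since $N$ is even, Lemma~\ref{lem:wegner} and (W) give, for fixed $\zeta$,
\[
\sup_{t\in\R}|\sigma_N(z,t)|\le\frac12\int_\R|\kappa_N(z,s)|\,w_N(s)\,ds\le N^Ce^{N\check Q(z)/2} .
\]
The rescaled coordinate of a real number $t$ has modulus at least $c\sqrt N(1+|t|)$. Hence the integral over $\R$ in \eqref{repro} contributes $O(N^{C-n/2})$, which tends to $0$. The other integral is
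\[
\int F_N(\zeta')\,\mathcal K_N(\zeta,\zeta')\,\sgn(\im z')\,\frac{a_N(z')}{a_N(z_0)}\,e^{-\psi_N(\zeta')}dA(\zeta').
\]
By (C) and (W), the ratio $a_N(z')/a_N(z_0)$ tends to $1$ and is at most $C(1+|\zeta'|)^A$. By Lemmas~\ref{lem:Gamma} and \ref{lem:test}, dominated convergence applies when $n$ is large. Thus
\[
\G u(\zeta)=\int\G u(\zeta')\,\mathcal K(\zeta,\zeta')\,e^{-2y'^2}dA(\zeta').
\]

By Lemmas~\ref{lem:Gamma} and \ref{lem:G}(1), $\mathcal K(\zeta,\zeta')=\G v_\zeta(\bar\zeta')$ for some $v_\zeta\in\Sch'_J$. Integrating \eqref{pars} over $y$ turns the last identity into $\G u(\zeta)=c_0\la v_\zeta,u\ra$, where $c_0=\pi\sqrt{\pi/2}$. Therefore $c_0v_\zeta=e^{-(t-\zeta)^2}$ in the interior of $J$. Put
\[
\mathcal K_J(\zeta,\zeta')=\frac1{c_0}\int_Je^{-(t-\zeta)^2-(t-\bar\zeta')^2}dt
=\frac1\pi\,e^{-(\zeta-\bar\zeta')^2/2}\,\Theta(\zeta+\bar\zeta').
\]
At a bulk point we have shown that $\mathcal K=\mathcal K_J$.

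At an edge point, $\mathcal K-\mathcal K_J$ is the transform of a distribution supported at $0$. For fixed $\zeta$ it is therefore $e^{-\bar\zeta'^2}$ times a polynomial in $\bar\zeta'$. Both kernels are $O(e^{y^2+y'^2})$, so this polynomial is bounded on the imaginary axis and hence constant. By Hermitian symmetry,
\[
\mathcal K-\mathcal K_J=\frac c{c_0}\,e^{-\zeta^2-\bar\zeta'^2}
\]
for a constant $c$. Consequently $|\mathcal K|e^{-y^2-y'^2}=|k_c|/c_0$. The limit of \eqref{var}, applied to the rescaled box $B_T$, is
\[
\iint_{B_T^2}|\mathcal K|^2e^{-2y^2-2y'^2}dA\,dA\le\int_{B_T}\mathcal K(\zeta,\zeta)e^{-2y^2}dA\le CT .
\]
Lemma~\ref{lem:mode} gives $c=0$. So $\mathcal K=\mathcal K_J$ for every subsequential limit. The kernel $\mathcal K_Je^{-y^2-y'^2}$ differs from the one in the theorem by unimodular factors that cancel in the determinant.

Now let $N$ be odd. There is then at least one real eigenvalue, and we condition on the largest one, $s$. By \eqref{density}, the other eigenvalues form an ensemble of even size $N-1$. It has potential $Q$, and its factors $a_{N-1}$ and $b_{N-1}$ may be taken to be
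\[
a_N(z)\,e^{-Q(z)}\frac{|z-s|^2}{|z_0-s|^2}\qquad\text{and}\qquad
b_N(t)\,e^{-Q(t)/2}\frac{(s-t)_+}{|z_0-s|}.
\]
These satisfy (W) and (C) uniformly in $s\in\R$, since $|z-s|\ge|\im z|$ and $|z_0-s|\ge\im z_0$. The even case applies to every sequence $s=s_N$, so the conditional correlation functions converge uniformly in $s$. Averaging over $s$ completes the proof. \qed

\subsection{The Proof of Theorem~\ref{thm:R}}

We need the following properties of the factor $q_+$. They are proved in the Appendix.

\begin{lemma}\label{lem:WH}
\begin{enumerate}
\item On $\R$ we have $q_+(-k)=\overline{q_+(k)}$ and $q_+(k)q_+(-k)=q(k)$. The operator $\Lambda=q_+(\D)$ is an automorphism of each of $\Sch$, $\Sch'$, $\Sch_J$ and $\Sch_J'$.
\item Let $y\to+\infty$ with $x$ bounded. There is a function $\nu(\zeta)$ such that $|\nu(\zeta)|^2e^{-2y^2}y^{\alpha+1}$ has a finite positive limit and, for each $j\ge0$,
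\[
p_\zeta^{(j)}(t)=(2iy)^j\,\nu(\zeta)\,e^{2iyt}\big(e^{-(t-x)^2}+o(1)\big).
\]
The error tends to $0$ in $L^\infty(dt)$, and for $j\ge1$ also in $L^1(dt)$.
\end{enumerate}
\end{lemma}

By (1), $h$ and $p$ are real on $\R$, each $h_\zeta$ lies in $\Sch$, and for $v\in\Sch'$ and $u\in\Sch$,
\begin{equation}\label{Lam}
\G v(\zeta)=\la\Lambda v,h_\zeta\ra,\qquad\la q(\D)v,u\ra=\la\Lambda v,\Lambda u\ra .
\end{equation}

\medskip\noindent\emph{Step 1: passage to the limit.} Put
\begin{align*}
\wh\kappa_N(\zeta,\zeta')&=r_N^2\,\kappa_N(z,z')\,e^{-P_N(\zeta)/2-P_N(\zeta')/2},\\
\wh\sigma_N(\zeta,t)&=r_N\,\sigma_N(z,z_0+r_Nt)\,e^{-P_N(\zeta)/2}.
\end{align*}
Let $\wh w_N$ be $a_Ne^{-\psi_N}$ on $\C_*$ and $b_Ne^{-\psi_N/2}$ on $\R$, as functions of $\zeta$. Scaling the rows and columns of the Pfaffian shows that
\[
r_N^{\ell+2m}R_{\ell,m}=\mathcal R[\wh\kappa_N,\wh\sigma_N,\wh w_N].
\]
The identity $\partial_t\wh\sigma_N=-\wh\kappa_N\wh w_N$ holds. So do \eqref{repro} and \eqref{var} for the rescaled objects, with $fe^{-P_N/2}$ in place of $f$. We have $\wh w_N\to w_\infty$, and (R) and (W) give $a_N,b_N\le C(1+|\zeta|)^A$ everywhere. It is thus enough to prove that $\wh\kappa_N\to\kappa_J$ and, if $b>0$, that $\wh\sigma_N\to\sigma_J$, locally uniformly.

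By \eqref{CS},
\[
|\wh\kappa_N(\zeta,\zeta')|\le C|\zeta-\zeta'|\sqrt{\Gamma_N(\zeta)\Gamma_N(\zeta')} .
\]
So the $\wh\kappa_N$ form a normal family. Let $\kappa$ be the limit along a subsequence. It is antisymmetric, and Lemma~\ref{lem:Gamma} gives
\begin{equation}\label{sharp}
|\kappa(\zeta,\zeta')|\le C|\zeta-\zeta'|\,\frac{e^{y^2+y'^2}}{\big((1+|y|)(1+|y'|)\big)^{(\alpha+1)/2}} .
\end{equation}
By Lemmas~\ref{lem:Gamma} and \ref{lem:G}(1), we also have $\kappa(\zeta,\cdot)=\G v_\zeta$ for some $v_\zeta\in\Sch_J'$.

Let $u\in\Sch_J$, and insert the test polynomials of Lemma~\ref{lem:test} in \eqref{repro}, with $n$ large. The integral over $\C_*$ converges by dominated convergence. If $b=0$ there is no other term. If $b>0$, write
\[
\wh\sigma_N(\zeta,t)=\wh\sigma_N(\zeta,0)-\int_0^t\wh\kappa_N(\zeta,s)\,\wh w_N(s)\,ds .
\]
For $\zeta$ in a compact set, the last integral converges and is $O((1+|t|)^A)$ uniformly in $N$. Take first a function $u$ with $\int u\ne0$. Then
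\[
\int_\R F_N\wh w_N\,dt\to b\sqrt\pi\int_\R u\,dt\ne0 ,
\]
so \eqref{repro} can be solved for $\wh\sigma_N(\zeta,0)$. It shows that this quantity converges locally uniformly. This argument does not depend on the parity of $N$. Hence $\wh\sigma_N$ converges locally uniformly to a function $\sigma$ with $\partial_t\sigma=-b\kappa$, and $\wh\sigma_N(\zeta,t)=O((1+|t|)^A)$ uniformly in $N$.

We may now pass to the limit in \eqref{repro} for every $u\in\Sch_J$. By \eqref{pars} and \eqref{symbol}, the result is
\begin{equation}\label{limeq}
\G u(\zeta)=b\int_\R\G u(t)\,\sigma(\zeta,t)\,dt+\la i\tau_c(\D)v_\zeta,u\ra ,
\end{equation}
where the first term on the right is absent if $b=0$.

\medskip\noindent\emph{Step 2: the equation in the interior of $J$.} Put $V_\zeta=\Lambda v_\zeta\in\Sch_J'$, so that $\kappa(\zeta,\zeta')=\la V_\zeta,h_{\zeta'}\ra$.

If $b=0$, then $i\tau_c(\D)=q(\D)\,d/dt$. By \eqref{Lam}, equation \eqref{limeq} reads $\la h_\zeta,\Lambda u\ra=\la V_\zeta',\Lambda u\ra$. Since $\Lambda u$ runs over all of $\Sch_J$,
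\begin{equation}\label{b0}
V_\zeta=p_\zeta+\text{const}\quad\text{in the interior of }J,
\end{equation}
where the constant may depend on $\zeta$.

If $b>0$, then $\sigma(\zeta,\cdot)=b\,\G s_\zeta$ for a suitable tempered primitive $s_\zeta$ of $-v_\zeta$. By \eqref{pars} with $y=0$, the right side of \eqref{limeq} equals
\[
\big\la\big(\pi b^2e^{-\D^2/2}+\D\tau_c(\D)\big)s_\zeta,u\big\ra=\la q(\D)s_\zeta,u\ra .
\]
Put $T_\zeta=\Lambda s_\zeta$. Arguing as before, we find
\begin{equation}\label{b1}
T_\zeta=h_\zeta\ \text{ in the interior of }J,\qquad T_\zeta'=-V_\zeta,\qquad\sigma(\zeta,t)=b\la T_\zeta,h_t\ra .
\end{equation}

At a bulk point these equations finish the proof. If $b>0$, then \eqref{b1} gives $\kappa=\kappa_\R$ and $\sigma=\sigma_\R$. If $b=0$, then \eqref{b0} and an integration by parts show that $\kappa-\kappa_\R$ does not depend on $\zeta'$. Since it is antisymmetric, it vanishes.

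\medskip\noindent\emph{Step 3: reduction to one parameter at the edge.} Let $J=(-\infty,0]$. Equations \eqref{b0} and \eqref{b1} determine $V_\zeta$ up to a finite combination of derivatives of the point mass at $0$ and, when $b=0$, a multiple of the indicator of $J$. Integrating by parts in the definition of $\kappa_J$, we find in both cases that
\[
\kappa(\zeta,\zeta')-\kappa_J(\zeta,\zeta')=\sum_{j\ge0}d_j(\zeta)\,p^{(j)}(-\zeta'),
\]
where the sum is finite for each $\zeta$.

Fix $\zeta$, put $\zeta'=iy'$, and let $y'\to+\infty$. Then $\kappa=O(y'|\nu(\zeta')|)$ by \eqref{sharp}. The same bound holds for $\kappa_J$ by Lemma~\ref{lem:WH}(2), since $p_\zeta$ is bounded and $p_\zeta'$ is integrable. On the other hand $p^{(j)}(-\zeta')\sim(2iy')^j\nu(\zeta')$. Hence $d_j=0$ for $j\ge2$. The functions $p$ and $p'$ are linearly independent, so antisymmetry gives a constant $c$ with
\begin{equation}\label{onepar}
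\kappa(\zeta,\zeta')=\frac12\int_{-\infty}^0W(t)\,dt+\frac c2\,W(0),\qquad
W=p_\zeta\,p_{\zeta'}'-p_\zeta'\,p_{\zeta'} .
\end{equation}

\medskip\noindent\emph{Step 4: the parameter vanishes.} Fix $T$, let $\zeta,\zeta'\in B_T+iY$, and let $Y\to+\infty$. By \eqref{sharp},
\[
|\kappa(\zeta,\bar\zeta)|\,w_\infty(\zeta)\le C,\qquad
|\kappa(\zeta,\zeta')|^2w_\infty(\zeta)w_\infty(\zeta')\le C|\zeta-\zeta'|^2/Y^2\to0 ,
\]
with $C$ independent of $T$. Since $p_{\bar\zeta'}=\overline{p_{\zeta'}}$ on $\R$, Lemma~\ref{lem:WH}(2) and \eqref{onepar} give
\[
\kappa(\zeta,\bar\zeta')=-i(y+y')\,\nu(\zeta)\overline{\nu(\zeta')}\,\big(k_c(\zeta-iY,\zeta'-iY)+o(1)\big).
\]
Moreover $y|\nu(\zeta)|^2w_\infty(\zeta)$ tends to a positive constant. Apply \eqref{var} to the rescaled box $B_T+iY$. Let first $N\to\infty$ and then $Y\to\infty$. We obtain
\[
\iint_{B_T^2}|k_c|^2\,dA\,dA\le CT .
\]
By Lemma~\ref{lem:mode}, $c=0$. Thus $\kappa=\kappa_J$.

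Finally let $b>0$, and put $T^0_\zeta=1_Jh_\zeta+\frac12h(-\zeta)1_{\R\setminus J}$. An integration by parts gives $\la-(T_\zeta^0)',h_{\zeta'}\ra=\kappa_J(\zeta,\zeta')$. Since $\G$ is injective, $T_\zeta^0$ and $T_\zeta$ have the same derivative. They agree on $(-\infty,0)$, so they are equal. By \eqref{b1}, $\sigma=\sigma_J$. All subsequential limits therefore coincide, and the theorem follows. \qed

\subsection{The Proof of Corollaries~\ref{cor:symp}, \ref{cor:real} and \ref{cor:count}}

For a symplectic ensemble a constant factor in $a_N$ has no effect, so we may take the profile to be $(|y|,0)$. Then $\tau(k)=(\pi/2)^{3/2}k$, the function $q$ is constant, and $h(t)=(\pi/2)^{-3/4}e^{-t^2}$. This gives Corollary~\ref{cor:symp}.

For the matrices of Section~\ref{ex:real}, the profile $(\mathfrak a(y/\sqrt\varrho),1)$ depends only on $\varrho$. For $\varrho=1$ it is the profile of the real Ginibre ensemble, and an integration by parts in \eqref{sinh} gives $\tau_c(k)=\pi(1-e^{-k^2/2})/k$. The function $\mathfrak a$ is strictly decreasing on $[0,\infty)$. By \eqref{sinh}, $k\tau(k)$ is therefore strictly increasing in $\varrho$ for each $k\ne0$. This gives Corollary~\ref{cor:real}.

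For Corollary~\ref{cor:count}, let $\mathcal N(I)$ be the number of real eigenvalues in $I\subset\R$. We have $\mathcal N\le1+\mathcal N(\mathcal N-1)$. Also, \eqref{density} and the Cauchy--Schwarz inequality give
\[
R_{2,0}(x,x')\le|x-x'|\sqrt{g_N(x)g_N(x')}\,w_N(x)w_N(x') .
\]
The proof of Lemma~\ref{lem:wegner} did not use that $z_0$ is a bulk or edge point. By compactness, $g_Ne^{-NQ}\le CN^{3/2}$ at all real points near $S\cap\R$. Hence the function
\[
E_N(x)=\E\,\mathcal N\big([x,x+N^{-1/2}]\big)
\]
is uniformly bounded near $S\cap\R$. Outside any neighborhood of $S\cap\R$ in $\R$ we have $Q-\check Q\ge c\log(2+|x|)$. By the first bound of Lemma~\ref{lem:wegner}, the expected number of real eigenvalues there is at most $1+o(1)$.

Now $\E L/\sqrt N=\int_\R E_N\,dx$. At each bulk point, Theorem~\ref{thm:R} gives $E_N(x)\to\delta(x)\sqrt{\partial\bar\partial Q(x)}$. Apply bounded convergence on $S\cap\R$, and let the neighborhood shrink to this compact set. \qed

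\appendix
\section*{Appendix. The Wiener--Hopf Factor}

We prove Lemma~\ref{lem:WH}. Condition (R) gives $a(y)\le C(1+|y|)^\alpha$. By dominated convergence in \eqref{symbol}, as $k\to+\infty$ we have $\tau_c(k)\sim ck^\alpha$ and $\tau_c^{(j)}(k)=o(k^\alpha)$ for $j\ge1$. Put $s=(\alpha+1)/2$ if $b>0$, and $s=(\alpha-1)/2$ if $b=0$. Then
\[
\ell(k)=\log q(k)-s\log(1+k^2)
\]
is smooth and even, it has a finite limit at infinity, and all its derivatives tend to $0$.

The integral defining $\log q_+$ is the Cauchy integral of the even function $\log q$. Hence $q_+(k)=(1-ik)^se^{\theta(k)}$, where $\theta$ is holomorphic in $H$ and $\re\theta$ is the Poisson integral of $\ell/2$. In particular, $q_+$ and $1/q_+$ are polynomially bounded in $H$. On $\R$ we have $|q_+|^2=q$. Since $q_+$ is real on the imaginary axis, we also have $q_+(-k)=\overline{q_+(k)}$.

On $\R$, the function $\im\theta$ is conjugate to $\ell/2$, so its derivative is a constant multiple of
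\[
\int_\R\frac{2\ell(k)-\ell(k+t)-\ell(k-t)}{t^2}\,dt .
\]
The integrand and each of its derivatives in $k$ are bounded by a constant times $\min(1,t^{-2})$, and they tend to $0$ as $|k|\to\infty$. It follows that $q_+$ is smooth on $\R$ and that
\[
(\log q_+)^{(j)}(k)\to0\quad\text{as }|k|\to\infty,\qquad j\ge1. \tag{A.1}
\]
So $q_+$ and $1/q_+$ are multipliers of $\Sch$ and $\Sch'$. By the Paley--Wiener--Schwartz theorem, they are Fourier transforms of distributions supported in $(-\infty,0]$. This proves (1).

For (2), substitute $k=2y+k'$ in the definition of $h$. This gives
\[
h_\zeta(t)=\frac{e^{y^2-2ixy}}{q_+(-2y)}\,e^{2iyt}\,\eta_y(t-x),\qquad
\wh{\eta_y}(k')=\sqrt\pi\,e^{-k'^2/4}\,\frac{q_+(-2y)}{q_+(-2y-k')} .
\]
By (A.1), the last quotient tends to $1$ locally uniformly, together with its derivatives. It and each of its derivatives are $O(e^{C|k'|})$ uniformly in $y$. Hence $\eta_y(t)\to e^{-t^2}$ in $\Sch$.

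If $b>0$, take $\nu(\zeta)=e^{y^2-2ixy}/q_+(-2y)$. The claim follows by differentiating in $t$. If $b=0$, divide this $\nu$ by $2iy$. The claim for $j\ge1$ follows in the same way. For $j=0$, two integrations by parts give
\[
\int_{-\infty}^te^{2iyt'}\eta_y(t'-x)\,dt'=\frac{1}{2iy}\big(e^{2iyt}\eta_y(t-x)+O(1/y)\big)
\]
uniformly in $t$. In both cases $|q_+(-2y)|^2=q(2y)\sim cy^{2s}$ gives the stated size of $\nu$. \qed

\end{document}
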